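\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\title{\Large Forward Pairing Heaps with Logarithmic Delete-min}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The forward variant of the pairing heap performs delete-min in a single left-to-right scan. Fredman, Sedgewick, Sleator and Tarjan proposed it in 1986 and left its analysis open. The best amortized bound known for its delete-min is $O(\log n\cdot 4^{\sqrt{\log n}})$. We prove that the unmodified structure takes $O(\log n)$ amortized time per delete-min, $O(\log\log n)$ per decrease-key, $O(1)$ per find-min and insert, and zero per meld. The first bound is optimal, and the second matches Fredman's lower bound. The proof carries out, inside the analysis, a grouping of trees like the one that Elmasry's heap performs explicitly.
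\end{abstract}

\section{Introduction}

A pairing heap \cite{fsst} keeps its items in one heap-ordered tree, with no balance information. Trees are combined by {\it linking} two roots: the one with the larger key, the {\it loser}, becomes the leftmost child of the {\it winner}. When the root is deleted, its children are first linked in neighbouring pairs. Three of the ways proposed in \cite{fsst} to combine the remaining trees are:

\begin{itemize}
\item {\it standard.} Link them one at a time, from right to left.
\item {\it multipass.} Repeat the pairing until one tree is left.
\item {\it forward.} Link them one at a time, from left to right. This can be done in the same scan as the pairing.
\end{itemize}

The standard variant was shown in \cite{fsst} to take $O(\log n)$ amortized time per operation. Iacono \cite{ia} lowered its bounds for {\it insert} and {\it meld}, and Pettie \cite{p} its bound for {\it decrease-key}. Fredman \cite{f} proved that, in a family of heaps generalizing pairing heaps, logarithmic bounds for the other operations force $\Omega(\log\log n)$ per {\it decrease-key}. Elmasry \cite{elm} attained that bound, with a costless {\it meld}, by adding a clean-up procedure to the structure. For the multipass variant, a logarithmic {\it delete-min} was established by Sinnamon and Tarjan \cite{st}.

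Much less is known about the forward variant. Its second pass reverses the order of the siblings, which ruins the potential function used for the standard variant. The $O(\sqrt n)$ bound of \cite{fsst} stood until Dorfman, Kaplan, Kozma and Zwick \cite{dkkz} proved $O(\log n\cdot4^{\sqrt{\log n}})$ for {\it insert} and {\it delete-min}. To our knowledge, no polylogarithmic bound has been proved. See Table \ref{t1}.

\begin{table}[tb]
\caption{Amortized bounds, with $\beta=\log n\cdot 4^{\sqrt{\log n}}$}
\label{t1}
\begin{center}\small
\begin{tabular}{|l|c|c|c|c|}
\hline
 & {\it insert} & {\it delete-min} & {\it decrease-key} & {\it meld}\\ \hline
with clean-up \cite{elm} & $O(1)$ & $O(\log n)$ & $O(\log\log n)$ & zero\\ \hline
multipass \cite{st} & $O(1)$ & $O(\log n)$ & $O(\log\log n\log\log\log n)$ & $O(1)$\\ \hline\hline
forward \cite{fsst} & $O(\sqrt n)$ & $O(\sqrt n)$ & $O(\sqrt n)$ & $O(\sqrt n)$\\ \hline
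forward \cite{dkkz} & $O(\beta)$ & $O(\beta)$ & -- & --\\ \hline
forward, this paper & $O(1)$ & $O(\log n)$ & $O(\log\log n)$ & zero\\ \hline
\end{tabular}
\end{center}
\end{table}

In this paper we settle the problem: the forward variant has the same bounds as the heap of \cite{elm}, with $n$ the largest heap size.

Our analysis has a parallel in \cite{elm}. There, each link carries the logarithm of a ratio of sizes, and attaching a displaced tree may raise this potential by $\log n$. The clean-up therefore gathers displaced trees into groups, so that the increase is paid once per group. The forward variant displaces trees in every {\it delete-min}, but they remain neighbours, so the groups need only exist in the analysis. We measure each tree against its own group and pay when it is linked across the boundary. Such a link can happen only at the ends of a group, and each pairing pass halves the group.

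Other ingredients also have predecessors. Black and white nodes, and charging to future deletions, are taken from \cite{ia,elm}. Truncated size ratios appear in \cite{p}. Defining sizes through the links that will not be cut is from \cite{st}, and Lemma \ref{tall} is modelled on the multipass analysis there. Groupings of siblings are also used in the boxes of \cite{dkkz}, the node groups of Tarjan and Xu \cite{tx}, and the lazy intervals of Chmel et al.\ \cite{splay}.

Section 2 recalls the data structure, Section 3 proves the bounds, Section 4 lists variations, and Section 5 states some open questions.

\section{The data structure}

The operations are those of \cite{fsst}:

\begin{itemize}
\item {\it find-min.} Report the root.
\item {\it insert.} Link a new node with the root.
\item {\it meld.} Link the two roots.
\item {\it decrease-key.} Lower the key. Unless the node is the root, detach it with its subtree and link it with the root.
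\item {\it delete-min.} Remove the root, and let $x_1,x_2,\ldots$ be its children from left to right.
\begin{enumerate}
\item[i.] {\it Pairing pass.} Link $x_1$ with $x_2$, $x_3$ with $x_4$, and so on. Let $y_1,\ldots,y_q$ be the roots that remain. At most one of them was unpaired.
\item[ii.] {\it Sweep.} In step $1$, make $y_1$ the {\it leader}. In step $i=2,\ldots,q$, link the leader with $y_i$, and make the winner the leader.
\end{enumerate}
\end{itemize}

Interleaving the two passes produces the same tree, so we analyze them separately.

A link of the first pass is a {\it pairing link}. A link of the sweep is a {\it takeover} if $y_i$ wins, and an {\it absorption} if the leader wins. Pairing links and takeovers are called {\it fresh}. Links done outside {\it delete-min} are called {\it outer}.

\section{Analysis}

All the bounds follow from one count of links. Logarithms are to base $2$.

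\begin{theorem}\label{main}
Consider a sequence of operations on initially empty forward pairing heaps, with $I$ insert, $K$ decrease-key and $D$ delete-min operations, and any number of melds. Suppose that no heap ever holds more than $n\ge4$ items that are later deleted. Then the number of links is
\[O(I+K\log\log n+D\log n).\]
\end{theorem}

Fix the sequence, and put $m=I+K+D$. A node is {\it white} if it is deleted during the sequence, and {\it black} otherwise. There are $D$ white nodes. We also classify the links by their future:

\begin{enumerate}
\item {\it Real} links end when their winner is deleted. Their winners are white. A {\it white link} is a real link whose loser is white as well.
\item {\it Void} links are cut by a {\it decrease-key}, or are never cut. There are at most $K+I$ of them, and at most $K$ have a white loser.
\end{enumerate}

Let $P$ be the number of pairing links. The sweeps do at most $P$ links, and there are at most $m$ outer links. It therefore suffices to bound $P$.

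The {\it list} of a node is the sequence of the children attached to it by real links. It changes only by growing at its left end. When the node is deleted, its list contains all its children and becomes the {\it root list}. Every link of the {\it delete-min} then replaces two neighbours in the root list by their winner.

A node is {\it unlisted} if it is in no list. It {\it exits} when it loses a void link, or when it is the root at the end of a {\it delete-min}. There are at most $m$ exits, of which at most $K+D$ are by white nodes. At the end of the sequence every node is unlisted.

The proof has three parts. Section 3.1 divides the nodes into two kinds and bounds the links across group boundaries. Section 3.2 applies this to every threshold of a numerical labelling, and reduces the problem to finding a labelling that changes little and seldom links nodes with close labels. Sections 3.3 and 3.4 construct such a labelling. None of this information is stored in the heap.

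\subsection{Groups}

Every node starts with {\it age} $0$. A pairing link sets the age of its winner to one plus the smaller of the two ages, and the age of its loser to $0$. Nothing else changes an age.

Let $t\ge1$ be an integer. A pairing link is {\it $t$-old} if one of its nodes enters it with age at least $t$. The link in step $i$ of a sweep is {\it $t$-old} if $y_{i-1}$ won a pairing link in the same operation and received age at least $t$.

\begin{lemma}\label{old}
At most $4P/2^t$ links are $t$-old.
\end{lemma}

\begin{proof}
Let $P_j$ count the pairing links that give their winner age at least $j$. A link counted in $P_{j+1}$ is, for each of its two nodes, the first pairing link after a win counted in $P_j$. Hence $P_{j+1}\le P_j/2$ and $P_t\le2P/2^t$. Each win counted in $P_t$ accounts for at most one $t$-old pairing link and one $t$-old link of a sweep.
\end{proof}

A {\it division} declares every node, at every moment, {\it light} or {\it heavy}, so that a real link with a light winner has a light loser. Nodes may {\it switch} between the two states at any time between links. Let $X$ be the number of switches.

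Fix a division. Fix also a set $M$ of real links that all have light losers, and that includes every real link with a light winner. A {\it streak} is a maximal sequence of links of $M$ that are consecutive among the real links won by one node. Let $R$ be the number of streaks.

Some light nodes are {\it marked}, by the following rules.

\begin{enumerate}
\item[M1.] A new node is unmarked. A node loses its mark when it exits or turns heavy.
\item[M2.] Just before a pairing link, if exactly one of the two nodes is marked, it loses its mark.
\item[M3.] Just before step $i\ge2$ of a sweep, the leader becomes marked if it is light and $y_i$ is marked. Otherwise it becomes unmarked.
\item[M4.] The loser of a link of $M$ becomes marked.
\end{enumerate}

No switch separates a link from its own applications of M2--M4. A link {\it leaks} if a mark is lost through M2 or M3. These two rules give the following property.

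\begin{quote}
$(*)$ If the loser of a real fresh link is marked when the link is done, then so is the winner. Hence the winner is light, and the link is in $M$.
\end{quote}

\begin{lemma}\label{leak}
The number of leaking links that are not $t$-old is $O(t(X+R+D))$.
\end{lemma}

\begin{proof}
We partition the marked nodes other than the leader into {\it groups}, each with a {\it counter}. Between operations, a group consists of consecutive nodes of one list, whose ages are all at least its counter. A node leaves its group when it loses its mark or becomes the leader. To {\it split} a group is to replace it by two new, possibly empty, groups with the same counter. The groups are maintained as follows.

\begin{enumerate}
\item[(a)] A streak opens a group with counter $0$. Each loser of the streak moves into this group.
\item[(b)] When a member turns heavy, its group is split at that member. A streak in progress continues with the part at the left end of its list.
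\item[(c)] When two marked nodes are paired, the winner is placed in whichever of their groups has the smaller counter. The loser exits or, by $(*)$, moves as in (a).
\item[(d)] After the pairing pass, the unpaired node, if marked, forms a new group with counter $0$. Every other group in the root list increments its counter.
\item[(e)] After the sweep, each group that came from the root list is split into pieces that are consecutive in their new lists, using as few splits as possible.
\end{enumerate}

The members of a group that are still in the root list stay consecutive there. Rule (c) ensures that the condition on ages holds again after (d).

{\it The number of groups.} Rules (a) and (d) open at most $R+D$ groups, and (b) does at most $X$ splits.

Now consider a group just before (e). Each remaining member was absorbed by a real link outside $M$, hence by a heavy leader. Let $u$ and $v$ be successive remaining members, in the order of the sweep, that are not neighbours in a list. The nodes between them in the root list were in their group. None of those left it through a switch, since (b) would have separated $u$ from $v$. There are two cases.

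\begin{itemize}
\item The same leader absorbed $u$ and $v$. Then it won another real link in between. The loser of that link left the group, so the link is in $M$. Thus a streak began between the two absorptions.
\item Different leaders absorbed them. Then the second leader lay between $u$ and $v$. It was marked, and so light, when it took over, and it was heavy when it absorbed $v$. Thus it switched between the two absorptions.
\end{itemize}

Different pairs $u,v$ give disjoint intervals of time, so (e) does at most $R+X$ splits. Altogether there are $O(X+R+D)$ groups.

{\it The leaks of a group.} Charge a leaking pairing link to the group of its marked node. The partner is an unmarked neighbour, so the marked node is at an end of the group. In one pass, this happens at most once at each end.

If step $i$ of a sweep leaks, then $y_i$ is unmarked and the leader was marked. The latter implies that $y_{i-1}$ was marked in step $i-1$. Charge the leak to the group that $y_{i-1}$ belonged to when that step began. Either $y_{i-1}$ was the last member of this group in the root list, or the group has since been split. So it is charged only once in this sweep.

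A group is therefore charged at most three times per {\it delete-min}, and its counter grows with every pairing pass that it goes through. It receives $O(t)$ charges while its counter is below $t$. Once its counter is at least $t$, every link charged to it is $t$-old.
\end{proof}

In the next two lemmas, $Z$ is either the set of white nodes or the set of black nodes. Let $L_Z$ be the number of real fresh links with a light winner and a loser in $Z$. Let $E_Z$ be the number of exits by nodes of $Z$.

\begin{lemma}\label{flow}
The number of fresh links of $M$ with a loser in $Z$ is at most
\[L_Z+E_Z+O(t(X+R+D))+4P/2^t.\]
\end{lemma}

\begin{proof}
Such a link marks its loser. Follow that node until it next loses either its mark or a real fresh link. This must happen, because no node is marked at the end of the sequence. Different links lead to different events of this kind.

If the node loses a real fresh link while still marked, that link is counted in $L_Z$, by $(*)$. Otherwise the mark is lost through an exit, a switch or a leak. Lemmas \ref{old} and \ref{leak} bound the leaks.
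\end{proof}

\begin{lemma}\label{mixed}
For any division, let $U$ be the number of real fresh links with a heavy loser. The number of real fresh links with a light loser in $Z$ is at most
\[L_Z+O(t(U+X+m))+4P/2^t.\]
\end{lemma}

\begin{proof}
Let $M$ consist of the real links with a light winner and the real fresh links with a light loser. By Lemma \ref{flow}, it is enough to show that $R=O(U+X+m)$.

We first count the takeovers with a heavy winner. At most $m$ are void, and at most $U$ are real with a heavy loser. Each of the others replaces a light leader by a heavy one. Between two of these in the same sweep, the leader changes from heavy to light, which takes a switch or a void link. So there are at most $D+X+m$ of them.

A node comes to be a heavy leader in step $1$, through a switch, or through such a takeover. Hence there are $O(U+X+m)$ pairs formed by a sweep and a node that is at some time a heavy leader in it.

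At most $D$ streaks are the first streak of their node. Any other streak of a node $x$ directly follows a real link outside $M$, which $x$ won while heavy. That link is fresh with a heavy loser, or outer, or an absorption. The first two kinds number at most $U+m$. In the third case, either $x$ switches before its next real link, or the absorption is the last real link that $x$ wins in that sweep. Both events occur $O(U+X+m)$ times.
\end{proof}

\subsection{The potential function}

A {\it labelling} of height $H\ge1$ gives each white node $x$ an integer label $h(x)\in[0,H]$, and each black node the label $-\infty$. Labels may change between links. In every real link, the label of the winner must be at least that of the loser.

The {\it gap} of a white link is the difference between its two labels. The {\it variation} $V$ is the sum of the absolute values of all changes of labels. We write $S=V+DH$.

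Given a labelling, we assign to each node a {\it ceiling} $\mu(x)\in[0,H]$ with $\mu(x)\ge h(x)$.

\begin{enumerate}
\item[C1.] A node that is new or exits gets ceiling $H$. When a label rises above the ceiling, the ceiling rises to it.
\item[C2.] Just before a pairing link, both nodes get the larger of their ceilings.
\item[C3.] Just before step $i\ge2$ of a sweep, the leader $p$ gets ceiling $\max\{h(p),\mu(y_i)\}$.
\item[C4.] After $x$ wins a real link against $y$, the ceiling of $y$ becomes $\min\{\mu(y),h(x)\}$.
\end{enumerate}

The {\it rank} of a white node is $r(x)=\mu(x)-h(x)$. When labels are logarithms of sizes, the rank of the loser of a fresh link is essentially the link potential of \cite{elm}. The difference is that an absorption never raises the loser's rank, however large the leader is.

For a white link, let $r_w$ and $r_l$ be the ranks of the winner and the loser, taken after C2 or C3 and before C4. When ranks are used below to define a division or another labelling, these are the values that apply to the link. The changes made by C2--C4 then count as changes between links.

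\begin{lemma}\label{rank}
Every white link has $r_w\le r_l$. If it is fresh, its gap is $r_l-r_w$. Moreover, there are integers $\theta_k\in(2^k,2^{k+1}]$, for $k\ge1$, with the following properties.
\begin{enumerate}
\item[i.] The number $X_k$ of times that a rank moves from below $\theta_k$ to at least $\theta_k$, or back, is
\[O\big((kS+P)/2^k+K+D\big).\]
\item[ii.] For $a\ge1$, the number $Y_{k,a}$ of white links with $r_w\ge\theta_k$ and $r_l<\theta_{k+a}$ is
\[O\big(((k+a)S+P)/2^k+2^a(K+D)\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The two ceilings are equal in a pairing link by C2, and in an outer link by C1. They are equal in a real takeover, because there $h(p)\le h(y_i)\le\mu(y_i)$. In a real absorption they are equal unless $h(p)>\mu(y_i)$, and in that case $r_w=0$ and C4 changes nothing. This proves the first two claims. It also shows that {\it every white link lowers the rank of its loser by exactly $r_w$.}

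For $\theta\ge2$, give each white node the potential $\min\{r(x),\theta\}$. We claim that the absolute changes of these potentials add up to
\begin{equation}\label{var}
O\big(S\log\theta+P+\theta(K+D)\big).
\end{equation}
The decreases exceed the increases by at most $\theta D$, so we bound the increases. Changes of labels contribute at most $V$, and exits at most $\theta(K+D)$. It remains to consider C2 and C3, which raise at most one ceiling per link.

For each $\tau\in\{1,\ldots,H\}$, call $x$ light if $h(x)<\tau$, and let $M$ be the set of real links with a light winner. This is a division. Comparing C1--C4 with M1--M4 shows that $x$ is marked exactly when $\mu(x)<\tau$. Thus a link that raises a ceiling by $\delta$ leaks for $\delta$ values of $\tau$.

These $H$ divisions have $V$ switches in total. In each of them $R\le D+X$, since a node switches between any two of its streaks. Put $t=\lceil\log\theta\rceil$. By Lemma \ref{leak}, the links that are not $t$-old raise ceilings by $O(tS)$ in total. By Lemma \ref{old}, the $t$-old links raise potentials by at most $\theta\cdot4P/2^t\le4P$. This proves (\ref{var}).

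For i, take $\theta=2^{k+1}$. The numbers of crossings of the $2^k$ integers in $(2^k,2^{k+1}]$ sum to at most (\ref{var}). Let $\theta_k$ be the one crossed least often.

For ii, take $\theta=2^{k+a+1}$. Each link counted in $Y_{k,a}$ lowers the potential of its loser by more than $2^k$.
\end{proof}

If the winner of a link has high rank, the loser usually has a still higher one. Such losers accumulate side by side and are later linked with each other. This cannot continue beyond rank $H$, which gives the next bound.

\begin{lemma}\label{tall}
The number $G_k$ of fresh white links with $r_w\ge\theta_k$ is
\[O\big(V+(K+D)H+kP/2^k\big).\]
\end{lemma}

\begin{proof}
Fix $j\ge1$. Call a node light if it is black or has rank at least $\theta_{j+1}$. Since $r_w\le r_l$, this is a division, and it has $X_{j+1}$ switches. Let $M$ be the set of real links whose winner has rank at least $\theta_j$ and whose loser is light.

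Consider the real link, if any, that a node wins directly after one of its streaks. Either the rank of the node has fallen below $\theta_j$, or the link is counted in $Y_{j,1}$. So $R\le D+X_j+Y_{j,1}$.

At least $G_j-Y_{j,1}$ fresh white links are in $M$. Apply Lemma \ref{flow} to the white nodes, with $t=j$. Here $L_Z=G_{j+1}$ and $E_Z\le K+D$. Together with Lemma \ref{rank}, this gives
\[G_j-G_{j+1}=O\big((j^2S+jP)/2^j+j(K+D)\big).\]
Ranks are at most $H$, so $G_j=0$ when $2^j\ge H$. Sum over $k\le j<\log H$, and use $\sum_{j<\log H}j=O(H)$.
\end{proof}

\begin{lemma}\label{reduce}
There are absolute constants $A$ and $c$ such that every labelling satisfies
\[P\le c\,\big(V+Q+(K+D)H+I\big),\]
where $Q$ is the number of fresh white links with gap less than $A$.
\end{lemma}

\begin{proof}
Let $W$ be the number of fresh white links. First call the black nodes light and the white nodes heavy, and apply Lemma \ref{mixed} to the black nodes with $t=3$. Here $X=L_Z=0$ and $U=W$. So at most $O(W+m)+P/2$ real fresh links have a black loser. Every other pairing link is white or void. Hence, for an absolute constant $c_1$,
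\begin{equation}\label{black}
P\le c_1(W+m).
\end{equation}

Next call a node light if it is black or has rank at least $\theta_k$, and put $A=2^{k+1}$. A real fresh link with a heavy loser is white and has gap at most $r_l<A$, so $U\le Q$. Apply Lemma \ref{mixed} to the white nodes:
\[W\le Q+G_k+O(t(Q+X_k+m))+4P/2^t.\]
By Lemmas \ref{rank} and \ref{tall},
\[W\le O\big(t(V+Q+(K+D)H+I)\big)+O\Big(\frac{k+t}{2^k}+\frac1{2^t}\Big)\cdot P.\]
Choose first $t$ and then $k$, both absolute constants, so that the coefficient of $P$ is at most $1/(2c_1)$. Substituting in (\ref{black}) completes the proof.
\end{proof}

\subsection{Debits}

Give each white node $x$ a {\it size} $s(x)$, initially $1$. Just before $x$ wins a white link against $y$, add $s(y)$ to $s(x)$. The nodes counted in $s(x)$ hang from $x$ by real links, so they stay below $x$ until it is deleted. Hence $s(x)\le n$.

Our {\it first labelling} is $h_1(x)=\lfloor\log s(x)\rfloor$, of height $\lfloor\log n\rfloor$. Its labels only grow, so $S\le2D\log n$. A link with a small gap can be charged to the future deletion of its winner.

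\begin{lemma}\label{debit}
For an integer $g\ge1$, at most $2^gD\log n$ white links have gap less than $g$ in the first labelling.
\end{lemma}

\begin{proof}
In such a link, the size of the loser is more than $2^{-g}$ times the new size of the winner. So the logarithm of the winner's size grows by at least $\log(1+2^{-g})\ge2^{-g}$. It grows by at most $\log n$ in total.
\end{proof}

\subsection{The time bounds}

Applied to the first labelling, Lemmas \ref{reduce} and \ref{debit} already give
\[P=O(I+(K+D)\log n).\]
This is the logarithmic bound for {\it delete-min}. To improve the bound for {\it decrease-key}, we need a labelling of smaller height.

\medskip
\noindent{\it Proof of Theorem \ref{main}.}
Let $r$, $\theta_k$, $X_k$ and $Y_{k,a}$ refer to the first labelling. Let $A$ be the constant of Lemma \ref{reduce}, and let $b\ge1$ be an integer constant to be chosen. Until it is chosen, the constants hidden by $O$ do not depend on $b$.

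Put $H_2=\lceil\log\log n\rceil$. A rank can reach $\theta_k$ only if $k<H_2$. Our {\it second labelling} is
\[h_2(x)=H_2-\big|\{k\ge b:\theta_k\le r(x)\}\big|.\]
Since $r_w\le r_l$ in every white link, this is a labelling of height $H_2$. Write
\[B=D\log n+(K+D)H_2+P/2^b.\]
By Lemma \ref{rank}, the variation of $h_2$ is at most $\sum_{b\le k<H_2}X_k=O(B)$.

Now consider a fresh white link whose gap in $h_2$ is less than $A$. There are two cases.

\begin{enumerate}
\item $r_w<\theta_b$. Then $r_l<\theta_{b+A}$, so the gap in $h_1$ is less than $g=2^{b+A+1}$. By Lemma \ref{debit}, there are at most $2^gD\log n$ such links.
\item $\theta_k\le r_w<\theta_{k+1}$ for some $k\ge b$. Then $r_l<\theta_{k+A}$. By Lemma \ref{rank}, there are at most $\sum_{b\le k<H_2}Y_{k,A}=O(B)$ such links.
\end{enumerate}

Lemma \ref{reduce}, applied to $h_2$, yields
\[P\le O\big(I+(K+D)H_2+2^gD\log n\big)+O(P/2^b).\]
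Choose $b$ so that the last term is at most $P/2$. Then $g$ is a constant, and $P=O(I+K\log\log n+D\log n)$. \hfill$\Box$
\medskip

Each operation takes constant time, plus constant time per link. A {\it meld} reduces the number of heaps by one, so its constant cost can be paid when a heap is created. The amortized costs are therefore $O(\log n)$ for {\it delete-min}, $O(\log\log n)$ for {\it decrease-key}, $O(1)$ for {\it find-min} and {\it insert}, and zero for {\it meld}.

\section{Variations}

Theorem \ref{main} covers some other operations and implementations.

\begin{itemize}
\item An arbitrary item can be deleted in $O(\log n)$ amortized time, by decreasing its key to $-\infty$ and calling {\it delete-min}.

\item The proof never uses the direction of either pass. It needs only that neighbours are paired, that at most one node is unpaired, and that the sweep runs from one end of the root list to the other. The theorem thus holds even if an adversary picks both directions anew for each {\it delete-min}, mixing the forward and the standard order at will.

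\item The proof never uses the keys. It holds for any rule that decides the winner of each link, and in particular for any way of breaking ties.
\end{itemize}

\section{Conclusion}

The forward variant of the pairing heap supports {\it delete-min} in logarithmic amortized time. Without any clean-up, it also has the bounds of \cite{elm} for the other operations. Three questions remain:

\begin{itemize}
\item The constants in our proof are very large. What is the true constant for {\it delete-min}?
\item Can $n$ be replaced by the size of the heap at the time of each operation?
\item Does {\it delete-min} stay logarithmic if, after the pairing pass, neighbouring trees are linked in an arbitrary order?
\end{itemize}

\end{document}
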